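\documentclass[10pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm, mathrsfs}
\usepackage[OT2, T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}

\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\newcommand{\F}{\mathbf{F}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\ol}[1]{\overline{#1}}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\tors}{tors}

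\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\title[Wu classes and Tate-Shafarevich groups]{Wu classes and the Tate-Shafarevich groups \\ of odd-dimensional varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety of odd dimension over a global field of characteristic not $2$. The $2$-primary Bloch-Kato Tate-Shafarevich group of its middle cohomology has order a square or twice a square. Poonen and Stoll determined which case occurs when $X$ is a curve. We do so in every dimension, by a sum of local invariants. The proof rests on an identification of the torsor of quadratic refinements of the intersection form with the Abel-Jacobi invariant of a Wu class. We deduce that for hypersurfaces over $\Q$ of any odd dimension at least $3$, the order is always a square in odd degree, and is twice a square with positive lower density in each even degree at least $4$.
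\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Motivation}

Let $k$ be a global field of characteristic not $2$, and let $X$ be a smooth, projective, geometrically connected variety over $k$ of odd dimension $n=2d-1$. Write $\ol X$ for its base change to a separable closure. The lattice
\[
T := H^{n}(\ol X;\Z_2(d))/\tors
\]
carries a perfect alternating pairing with values in $\Z_2(1)$. Bloch and Kato \cite{BK90} attach to $T$ a Selmer group. Its quotient by the maximal divisible subgroup is a finite $2$-group, which we denote by $\Sha(X)$. The order of this group enters their conjecture on the $L$-function of $H^n(X)$ at the central point. For a curve with Jacobian $J$, it is the $2$-primary part of the Tate-Shafarevich group of $J$ modulo divisible elements.

Flach \cite{Fl90} constructed a non-degenerate skew-symmetric pairing
\[
\langle\cdot,\cdot\rangle \colon \Sha(X)\times\Sha(X)\to\Q/\Z,
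\]
and likewise at the odd primes. At an odd prime such a pairing forces the order to be a square. At the prime $2$ it allows twice a square as well.

\begin{question}\label{question}
For which $X$ is $\#\Sha(X)$ a square?
\end{question}

For elliptic curves it always is, by Cassels \cite{Ca62}. For arbitrary curves the answer is due to Poonen and Stoll \cite{PS99}, and it has two parts.
\begin{itemize}
\item There is an explicit element $c\in\Sha(X)[2]$ with $\langle x,x\rangle=\langle x,c\rangle$ for all $x$. The order is a square exactly when $\langle c,c\rangle=0$.
\item A place $v$ is called \emph{deficient} for a curve of genus $g$ if the curve has no divisor of degree $g-1$ over $k_v$. Then $\langle c,c\rangle$ is half the number of deficient places, modulo $\Z$ \cite[\S 8]{PS99}.
\end{itemize}
Poonen and Stoll raised the problem of carrying the first part over to Flach's setting \cite[\S 5]{PS99}, and Morgan and Smith \cite{MS} solved it. The second part is the one that decides Question \ref{question}. It depends on the theory of divisors and theta characteristics on a curve, and to our knowledge neither a notion of deficiency nor a formula for $\langle c,c\rangle$ has been given for varieties of higher dimension.

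\subsection{Results}

We answer Question \ref{question} in all odd dimensions. The role of the canonical class of a curve is taken by the following characteristic class. Let $x_1,\dots,x_n$ be the Chern roots of $TX$, and set
\begin{equation}\label{eq: lambda}
Q(x):=1+\sum_{j\geq 0}x^{2^j},\qquad \lambda:=\Big[\prod_{i=1}^n Q(x_i)\Big]_d\in H^{2d}(X;\Z_2(d)),
\end{equation}
where $[\,\cdot\,]_d$ is the part of degree $d$ in the $x_i$. Thus $\lambda=c_1$ for a curve and $\lambda=c_1^2-c_2$ for a threefold. The restriction $\ol\lambda$ of $\lambda$ to $\ol X$ is always divisible by $2$.

In Definition \ref{def: deficient} we attach to each place $v$ an invariant $\delta_v\in\Z/2\Z$, and call $v$ \emph{deficient} if $\delta_v=1$. It is easiest to describe when $v$ is finite and $H^{2d}(\ol X;\Z_2)$ is torsion-free. In that case there is a class $\theta\in H^{2d}(X_{k_v};\Z_2(d))$ such that $\lambda-2\theta$ vanishes geometrically and has Abel-Jacobi invariant in $H^1_f(k_v;T)$. The place is deficient exactly when the self-intersection
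\[
\int\theta^2\in H^2(k_v;\Z_2(1))=\Z_2
\]
is odd. If $H^{2d}(\ol X;\Z_2)$ has torsion, one first fixes an \emph{admissible} Galois-invariant half of $\ol\lambda$ (Definition \ref{def: admissible}). Such a half always exists, and the following theorem holds for every choice of it.

\begin{thm}\label{thm: main}
Let $X$ be a smooth, projective, geometrically connected variety of odd dimension over a global field of characteristic not $2$. The number $N$ of deficient places is finite, and $\langle c,c\rangle=N/2$ in $\Q/\Z$. Hence $\#\Sha(X)$ is a square if $N$ is even, and twice a square if $N$ is odd.
\end{thm}

No conjecture on finiteness or on algebraic cycles is assumed, and there is no hypothesis on the reduction of $X$. For curves our notion of deficiency is that of Poonen and Stoll (Proposition \ref{prop: curves}).

The geometric input is valid over any field. Put $M:=H^n(\ol X;\Z/2\Z)$. The quadratic forms on $M$ which refine the intersection pairing form a Galois torsor under $M$, with class $c_M$.

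\begin{thm}\label{thm: theta}
Let $X$ be a smooth, projective, geometrically connected variety of odd dimension over a field $K$ of characteristic not $2$. Then $\lambda \bmod 2$ vanishes on $\ol X$, and its Abel-Jacobi invariant in $H^1(K;M)$ equals $c_M$.
\end{thm}

For instance, if $\lambda$ is divisible by $2$ over $K$, then the Galois group acts on $M$ through an orthogonal group.

The local invariants can be computed in practice. We illustrate this with hypersurfaces, ordering forms with integer coefficients by the maximum of the absolute values of the coefficients.

\begin{thm}\label{thm: hypersurfaces}
Let $d\geq2$, and consider smooth hypersurfaces $X\subset\PP^{2d}_{\Q}$ of degree $e$.
\begin{enumerate}
\item If $e$ is odd, then the pairing on $\Sha(X)$ is alternating.
\item If $p\equiv-1\pmod{16}$ is prime, then $\#\Sha(X)$ is twice a square for
\[
X\colon\quad x_0^4+px_1^4+p^2x_2^4+\sum_{i=1}^{d-1}(y_i^4-z_i^4)=0.
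\]
\item If $e\geq4$ is even, then the forms for which $\#\Sha(X)$ is a square, and those for which it is twice a square, both have positive lower density.
\end{enumerate}
\end{thm}

\begin{remark}
For a quartic threefold, $T$ is the Tate module of the intermediate Jacobian, a principally polarized abelian variety of dimension $30$ over the ground field \cite{De72}. In this case Theorem \ref{thm: hypersurfaces} concerns a classical Tate-Shafarevich group, modulo its divisible part.
\end{remark}

\subsection{Overview of the proof}

\subsubsection*{Step 1: Reduction to the theta torsor} By \cite{MS}, the element $c$ comes from the torsor of quadratic refinements of the pairing on $T/2$. We recall this in \S\ref{sec: pairings}, along with the cochain formula for Flach's pairing.

\subsubsection*{Step 2: Relation to the Wu class} The class $c_M$ is characterized by the identity $\xi\smile\xi=\xi\smile c_M$, where $\xi$ is a versal $M$-torsor over a variety $B$. After extending the ground field, we lift $\xi$ to a class of degree $2d$ on $X\times B$. Its square is a Steenrod square, which the Wu formula for $X\times B\to B$ converts into a product with $\lambda$. This gives Theorem \ref{thm: theta} in \S\ref{sec: Wu}.

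\subsubsection*{Step 3: Halving the Wu class} Flach's pairing is non-local because it requires a global $2$-cochain bounding a certain $3$-cocycle. Step 2 supplies a cochain $\theta$ which behaves like $\lambda/2$, and for the pair $(c,c)$ the product $\theta\smile\lambda$ is such a bounding cochain. The remaining terms are local. This gives Theorem \ref{thm: main} in \S\ref{sec: halving}.

\subsubsection*{Step 4: Calculation of the local terms} In \S\ref{sec: local} we give one criterion for $\delta_v=0$ and one for $\delta_v=1$. In \S\ref{sec: hypersurfaces} we apply them to hypersurfaces with nodal reduction and to hypersurfaces containing a cone over a plane curve, and finish with a sieve.

\subsection{Comparison with earlier arguments}

For a curve, Theorem \ref{thm: theta} expresses the correspondence between theta characteristics and quadratic forms \cite{At71, Mu71}. Its relation to self cup products and to $c$ is due to Poonen and Rains \cite{PR11}. In topology, the principle that a trivialization of a Wu class produces a quadratic refinement goes back to Browder \cite{Br69}, and Hopkins and Singer \cite{HS05} developed it for integral lifts in families. For complex complete intersections see Wood \cite{Wo79} and Beauville \cite{Be86}. Theorem \ref{thm: theta} is a Galois-theoretic counterpart of this principle.

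\'Etale Stiefel-Whitney classes were introduced by Urabe \cite{Ur96} and Feng \cite{Fe20}. Feng lifted the middle Wu class of a variety over a finite field to a polynomial in Chern classes, and deduced that the Artin-Tate pairing is alternating. We need this expression in Chern classes over a general base, together with the relative Wu theorem; both are provided by Benoist \cite{Ben}. Carmeli, Shusterman and Zehavi \cite{CSZ} prove a Wu formula over rings of $S$-integers, in which the series $Q$ also occurs. We do not use their formula, and Theorem \ref{thm: main} requires no model of $X$ at the bad places. The strategy of sieving over local conditions in Theorem \ref{thm: hypersurfaces}(3) is that of \cite[\S 9]{PS99} for hyperelliptic curves.

\section{Pairings for symplectic Galois lattices}\label{sec: pairings}

Throughout, fields have characteristic not $2$, and cohomology is continuous \'etale or Galois cohomology. We set $V:=T\otimes\Q_2$, and identify $\mu_2$ with $\Z/2\Z$.

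\subsection{The theta torsor}

Let a profinite group $G$ act on a finite $\F_2$-vector space $M$, preserving a perfect alternating form $b$. The functions $q\colon M\to\F_2$ with $q(x+y)=q(x)+q(y)+b(x,y)$ form a torsor under $\Hom(M,\F_2)\cong M$. We write $c_M\in H^1(G;M)$ for its class, and abbreviate $c_{T/2}$ to $c_T$.

\begin{lemma}[Poonen-Rains \cite{PR11}]\label{lem: self cup}
For all $x\in H^1(G;M)$ we have $x\smile x=c_M\smile x$ in $H^2(G;\F_2)$.
\end{lemma}

\begin{proof}
Fix $q$. Then $c_M$ is represented by the cocycle $(c_g)$ with $b(c_g,m)=q(g^{-1}m)+q(m)$. If $(x_g)$ is a cocycle, then
\[
q(x_g)+q(x_h)+q(x_{gh})=q(x_h)+q(gx_h)+b(x_g,gx_h)=b(c_g+x_g,gx_h).
\]
The left side is a coboundary.
\end{proof}

\subsection{Local conditions}

Let $X$ be defined over a local field $K$. The subspace $H^1_f(K;V)\subset H^1(K;V)$ consists of the unramified classes if the residue characteristic is odd, and of the classes which die in $H^1(K;V\otimes B_{\mathrm{cris}})$ if it is $2$. For archimedean $K$ both spaces are zero. In each case $H^1_f(K;V)$ is its own annihilator under the Tate pairing \cite[Proposition 3.8]{BK90}; in residue characteristic $2$ this uses that $V$ is de Rham \cite{Fa89}.

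Let $H^1_f(K;T)$ and $H^1_f(K;V/T)$ be its preimage and its image. Let $W_m\subset H^1(K;T/2^m)$ be the image of $H^1_f(K;T)$.

\begin{lemma}\label{lem: local conditions}
The group $W_m$ is the preimage of $H^1_f(K;V/T)$ under the map induced by $2^{-m}\colon T/2^m\to V/T$, and it is its own annihilator. Moreover $c_T\in W_1$.
\end{lemma}

\begin{proof}
Clearly $W_m$ lies in the preimage. Conversely, suppose that $x$ and $\alpha\in H^1_f(K;V)$ have the same image in $H^1(K;V/T)$. Then $2^m\alpha$ comes from some $a\in H^1_f(K;T)$, and $x-a$ dies in $H^1(K;V/T)$. So $x-a$ comes from $H^0(K;V/T)$, and is the reduction of a torsion class in $H^1(K;T)$. Torsion classes lie in $H^1_f(K;T)$, which proves the first claim.

The second claim follows, since $H^1_f(K;T)$ and $H^1_f(K;V/T)$ are exact annihilators under Tate duality. Finally, $H^2(K;\Z_2(1))$ is torsion-free (it is zero for archimedean $K$), so $a\smile a=0$ for $a\in H^1_f(K;T)$. By Lemma \ref{lem: self cup}, $c_T$ annihilates $W_1$.
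\end{proof}

\subsection{Flach's pairing}\label{subsec: Flach}

Now let $X$ be defined over the global field $k$. The Selmer group consists of the classes in $H^1(k;V/T)$ which lie in $H^1_f(k_v;V/T)$ for every $v$, and $\Sha(X)$ is its quotient by the maximal divisible subgroup. By Lemma \ref{lem: local conditions}, $c_T$ defines an element $c\in\Sha(X)[2]$.

\begin{thm}[{Flach \cite{Fl90}; Morgan-Smith \cite[\S 1.3, Theorem 1.7]{MS}}]\label{thm: MS}
The pairing on $\Sha(X)$ is non-degenerate and skew-symmetric, and $\langle x,x\rangle=\langle x,c\rangle$ for all $x\in\Sha(X)$.
\end{thm}

Flach works over number fields, and \cite{MS} covers all global fields of characteristic not $2$. The element $c$ is defined there by an extension whose splittings are the quadratic refinements, so it agrees with ours.

\begin{cor}\label{cor: order}
The order of $\Sha(X)$ is a square if $\langle c,c\rangle=0$, and twice a square otherwise.
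\end{cor}

\begin{proof}
This is the argument of \cite[\S 6]{PS99}. The pairing is alternating on $c^\perp$, and a finite group with a non-degenerate alternating pairing has square order. Apply this to $\Sha(X)$ if $c=0$, to $c^\perp/\langle c\rangle$ if $c\neq0$ and $\langle c,c\rangle=0$, and to $c^\perp$ if $\langle c,c\rangle\neq0$.
\end{proof}

We spell out the definition of the pairing in the one case that we need (see \cite[Definition 3.2]{MS}). Choose a cochain $a\in C^1(k;T)$ whose reduction $\varphi$ mod $2$ is a cocycle representing $c_T$. Choose a $2$-cochain $\epsilon$ with values in $\mathbf{G}_m$ such that $d\epsilon=\frac12 da\smile\varphi$, where the right side has values in $\mu_2$. For each $v$, choose a cocycle $a_v\in Z^1(k_v;T)$ with class in $H^1_f(k_v;T)$ and with $a_v\equiv a \pmod 2$. Then
\begin{equation}\label{eq: Flach}
\langle c,c\rangle=\sum_v\inv_v\Big(\frac{a-a_v}{2}\smile\varphi-\epsilon\Big).
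\end{equation}

\section{The middle Wu class}\label{sec: Wu}

In this section $K$ is any field of characteristic not $2$, and $f\colon X\to\Spec K$ is smooth, projective and geometrically connected of dimension $n=2d-1$.

\subsection{Cochains and Abel-Jacobi invariants}\label{subsec: cochains}

Take sections over $\ol X$ of the cosimplicial Godement resolutions of the sheaves $\Z/2^m\Z(d)$ on $X$, pass to the limit over $m$, and shift by $n$. This gives a complex
\[
\sC\simeq R\Gamma(\ol X;\Z_2(d))[n]
\]
of torsion-free, $2$-adically complete Galois modules, such that $\sC/2^m$ is a complex of discrete modules which computes cohomology mod $2^m$. We write $C^*(K;\sC)$ for the total complex of continuous cochains, so that $H^1(K;\sC)=H^{2d}(X;\Z_2(d))$. All subquotients used below are $2$-adically complete with torsion of bounded exponent, so taking continuous cochains preserves the exact sequences between them.

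Let $\sP:=\tau_{\leq0}\sC$. The quotient $\sC/\sP$ is torsion-free, and there is a surjection $\sP\to T$, which we denote by $u\mapsto u_T$. The cup product gives a map of complexes
\[
\sC\otimes\sC\to\sI:=\tau_{\geq0}\big(R\Gamma(\ol X;\Z_2(2d))[2n]\big).
\]
By the trace isomorphism, $\sI$ is a torsion-free resolution of $\Z_2(1)\subset\sI^0$. Since $\sI$ vanishes in negative degrees,
\begin{equation}\label{eq: factors}
\text{the product on $\sP\otimes\sP$ factors through the pairing $T\otimes T\to\Z_2(1)$.}
\end{equation}
Under an extension of the ground field, these complexes change by quasi-isomorphisms which respect the products. We will not distinguish between them.

Let $\Lambda$ be $\Z_2$ or $\Z/2^m\Z$. A class $y\in H^{2d}(X;\Lambda(d))$ is \emph{geometrically trivial} if it vanishes on $\ol X$. It then comes from a unique class in $H^1(K;\tau_{\leq0}(\sC\otimes\Lambda))$, whose image in $H^1(K;H^n(\ol X;\Lambda(d)))$ is the \emph{Abel-Jacobi invariant} $\AJ(y)$. For $\Lambda=\Z_2$ we project it further to $H^1(K;T)$. For the same reason as in \eqref{eq: factors}, geometrically trivial classes satisfy
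\begin{equation}\label{eq: AJ product}
f_*(yy')=\pm\AJ(y)\smile\AJ(y').
\end{equation}
By proper base change, all of this applies also to $f\colon X\times B\to B$ for a $K$-variety $B$, and to classes which vanish on its geometric fibers.

\subsection{The relative Wu theorem}

For the rest of \S\ref{sec: Wu}, coefficients are $\Z/2\Z$ unless indicated. Let $\varpi\in H^1(K)$ be the class of $-1$. The total Steenrod square satisfies $\Sq\varpi=\varpi+\varpi^2$, and $\Sq x=x+\varpi x+x^2$ if $x$ is the first Chern class of a line bundle \cite[Lemma 2.2]{Ben}. The total \'etale Stiefel-Whitney class of $TX$ is
\[
w=\prod_i(1+\varpi+x_i)
\]
by \cite[Lemma 2.4]{Ben}; over finite fields this is \cite[Theorem 5.10]{Fe20}.

\begin{thm}[{Benoist \cite[Theorem 2.5]{Ben}}]\label{thm: Benoist}
Let $B$ be a smooth quasi-projective $K$-variety, and let $f\colon X\times B\to B$ be the projection. Then $\Sq(f_*y)=f_*(\Sq(y)\,w^{-1})$ for all $y\in H^*(X\times B)$.
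\end{thm}

Define the total Wu class by $\nu=\sum_i\nu_i:=\Sq^{-1}w\in\prod_iH^i(X)$. Applying Theorem \ref{thm: Benoist} to $y\nu$ gives
\begin{equation}\label{eq: Wu}
f_*\Sq(y)=\Sq f_*(y\nu).
\end{equation}

\begin{lemma}\label{lem: Wu classes}
The class $\nu_{2d}-\lambda$ is a multiple of $\varpi^2$, and $\nu_{2d-1}$ is a multiple of $\varpi$. The class $\lambda \bmod 2$ is geometrically trivial, and the intersection form on $M=H^n(\ol X)$ is alternating.
\end{lemma}

\begin{proof}
The formulas above express $\nu$ as a power series in $\varpi$ and the $x_i$, symmetric in the $x_i$. Modulo $\varpi$ we have $\Sq Q(x)=1+\sum_j(x+x^2)^{2^j}=1+x$, so $\nu\equiv\prod Q(x_i)$. As $\varpi$ has degree $1$ and the $x_i$ have degree $2$, the first sentence follows.

On $\ol X$, equation \eqref{eq: Wu} says that $\int\Sq^iy=\int y\nu_i$. Since $\Sq^{2d}$ vanishes on $H^{2d-2}$, Poincar\'e duality shows that $\nu_{2d}$ vanishes on $\ol X$. For $y\in M$ we get $\int y^2=\int y\nu_{2d-1}=0$.
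\end{proof}

\subsection{Proof of Theorem \ref{thm: theta}}

Let $\gamma:=c_M-\AJ(\lambda\bmod 2)\in H^1(K;M)$. We must show that $\gamma=0$.

\subsubsection{Step 1} Every field has a regular extension which is pseudo algebraically closed, and such a field has cohomological dimension at most $1$ \cite[Proposition 13.4.6, Theorem 11.6.2]{FJ}. A regular extension induces a surjection of absolute Galois groups, hence an injection on $H^1(-;M)$. So we may assume that $K$ has cohomological dimension at most $1$.

This has two consequences. First, $\varpi^2=0$, so $\nu_{2d}=\lambda$. Second, for Galois modules over $\F_2$ we have
\[
\Ext^j(M,M')=H^j(K;\Hom(M,M'))=0\quad\text{for } j\geq2.
\]
Hence the connecting morphism $M\to\tau_{<0}(\sC/2)[1]$ vanishes, and $\tau_{\leq0}(\sC/2)\to M$ has a section $s$ in the derived category.

\subsubsection{Step 2} View $M$ as a finite \'etale group scheme. Let $U$ be the free locus in the sum of two copies of its regular representation, and put $B:=U/M$. Let $\xi\in H^1(B;M)$ be the class of the torsor $U\to B$. The complement of $U$ has codimension at least $2$, so $H^1(\ol U)=0$. Therefore $\xi$ identifies $H^1(\ol B)$ with $\Hom(M,\F_2)\cong M$.

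The class $\gamma\smile\xi\in H^2(B)$ vanishes on $\ol B$. By multiplicativity of the Hochschild-Serre spectral sequence, its image in $H^1(K;H^1(\ol B))=H^1(K;M)$ is $\gamma$. It is thus enough to prove that $\gamma\smile\xi=0$.

\subsubsection{Step 3} Let $y\in H^{2d}(X\times B)$ be the image of $\xi$ under $s$. It vanishes on the geometric fibers over $B$, and $\AJ(y)=\xi$. The part of \eqref{eq: Wu} in $H^2(B)$ reads
\[
f_*(y^2)=f_*(y\lambda)+\Sq^1f_*(y\nu_{2d-1})+\Sq^2f_*(y\nu_{2d-2}).
\]
For any $\beta\in H^{2d-2}(X)$, the class $f_*(y\beta)\in H^0(B)$ can be computed on a geometric fiber, so it is zero. Since $\nu_{2d-1}$ has the form $\varpi\beta$, the last two terms vanish. By \eqref{eq: AJ product} we are left with
\[
\xi\smile\xi=\AJ(\lambda\bmod2)\smile\xi.
\]
Lemma \ref{lem: self cup}, applied to $\pi_1(B)$, gives $\xi\smile\xi=c_M\smile\xi$. Hence $\gamma\smile\xi=0$. \qed

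\section{Halving the Wu class}\label{sec: halving}

\subsection{Splittings}

We keep the notation of \S\ref{subsec: cochains}. Note that $H^1(K;\sC/\sP)$ is the group of Galois invariants in $H^{2d}(\ol X;\Z_2(d))$.

\begin{defn}\label{def: admissible}
A \emph{splitting} is a pair of cochains $\theta\in C^1(K;\sC)$ and $u\in C^1(K;\sP)$ such that
\[
\lambda_0:=2\theta+u
\]
is a cocycle representing $\lambda$. As $\sC/\sP$ is torsion-free, $d\theta=-\frac12du$ lies in $C^2(K;\sP)$. So $\theta$ defines a class $\ol\theta\in H^1(K;\sC/\sP)$ with $2\ol\theta=\ol\lambda$, which we call the \emph{half} of the splitting. Also $u_T$ is a cocycle mod $2$. The splitting is \emph{admissible} if this cocycle represents $c_T$.
\end{defn}

\begin{lemma}\label{lem: moves}
Two splittings with the same half are related by one move of each of the following types, in this order:
\begin{enumerate}
\item[(a)] $(\theta,u)\mapsto(\theta+d\alpha,u)$ with $\alpha\in C^0(K;\sC)$;
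\item[(b)] $(\theta,u)\mapsto(\theta,u+d\pi)$ with $\pi\in C^0(K;\sP)$;
\item[(c)] $(\theta,u)\mapsto(\theta+z,u-2z)$ with $z\in C^1(K;\sP)$.
\end{enumerate}
In particular, admissibility depends only on the half.
\end{lemma}

\begin{proof}
Write $\theta'-\theta=d\alpha+z$ and $\lambda_0'-\lambda_0=d\beta$, and set $\pi:=\beta-2\alpha$. Then $d\pi=2z+u'-u$ lies in $C^1(K;\sP)$. The differential is injective on $C^0(K;\sC/\sP)$, so $\pi\in C^0(K;\sP)$.
\end{proof}

\begin{prop}\label{prop: admissible}
An admissible half exists. It is unique if $H^{2d}(\ol X;\Z_2)$ is torsion-free.
\end{prop}

\begin{proof}
Only existence needs proof. Put $H:=H^n(\ol X;\Z_2(d))$ and $M_0:=H_{\tors}/2$, so that $M_0\subset H/2\subset M$. The quotient of $M$ by $H/2$ is $H^{2d}(\ol X;\Z_2(d))[2]$, which has the same dimension as $M_0$ by Poincar\'e duality. As $M_0$ is orthogonal to $H/2$, we get $M_0^\perp=H/2$ and $M_0^\perp/M_0=T/2$.

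A quadratic refinement on $M$ is linear on $M_0$, so some refinements vanish on $M_0$. These form a torsor under $M_0^\perp$, and each induces a refinement on $T/2$. We obtain a class $c'\in H^1(K;H/2)$ which maps to both $c_M$ and $c_T$.

The complex $\sP/2$ is the preimage of $H/2$ in $\tau_{\leq0}(\sC/2)$, so there is an exact sequence
\[
0\to\sP/2\to\tau_{\leq0}(\sC/2)\oplus H/2\to M\to0.
\]
By Theorem \ref{thm: theta}, the classes $\lambda\bmod2$ and $c'$ have the same image in $H^1(K;M)$. They therefore come from one class in $H^1(K;\sP/2)$. Lift a cocycle representing it to $u\in C^1(K;\sP)$. After changing a representative $\lambda_0$ of $\lambda$ by a coboundary, we have $\lambda_0\equiv u\pmod2$. Then $\theta:=(\lambda_0-u)/2$ gives an admissible splitting.
\end{proof}

\subsection{The local invariant}

Let $K$ be a local field, and fix an admissible half $\ol\theta$. Call a splitting with half $\ol\theta$ an \emph{$f$-splitting} if $u_T$ is a cocycle with class in $H^1_f(K;T)$.

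Every splitting with half $\ol\theta$ becomes an $f$-splitting after a move of type (c). Indeed, since $c_T\in W_1$, there is a cocycle $a\equiv u_T\pmod2$ with class in $H^1_f(K;T)$, and we may take for $z$ any lift of $(u_T-a)/2$.

For an $f$-splitting we have $(d\theta)_T=0$. By \eqref{eq: factors}, the product of $d\theta$ with any cochain of $\sP$ is then zero. Hence
\begin{equation}\label{eq: coboundary}
d(\theta\smile\lambda_0)=d\theta\smile(2\theta+u)=2\,d\theta\smile\theta.
\end{equation}
So $\theta\smile\lambda_0$ is a cocycle mod $2$, with a class in $H^2(K;\sI/2)=H^2(K;\mu_2)$.

\begin{defn}\label{def: deficient}
Define $\delta(X)\in\Z/2\Z$ by
\[
\tfrac12\delta(X)=\inv_K[\theta\smile\lambda_0\bmod2]
\]
for an $f$-splitting $(\theta,u)$. We say that $X$ is \emph{deficient} if $\delta(X)=1$. Over a global field $k$, we fix an admissible half over $k$, use it at every place, and write $\delta_v:=\delta(X_{k_v})$.
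\end{defn}

\begin{lemma}
The invariant $\delta(X)$ is independent of the $f$-splitting with half $\ol\theta$.
\end{lemma}

\begin{proof}
We use Lemma \ref{lem: moves} and compute mod $2$. Moves (a) and (b) preserve $f$-splittings. Move (a) changes $\theta\smile\lambda_0$ by $d(\alpha\smile\lambda_0)$. Move (b) changes it by $\theta\smile d\pi$, which equals $d(\theta\smile\pi)$ because $d\theta\smile\pi=0$.

If a move (c) joins two $f$-splittings, then $z_T$ is a cocycle and $2[z_T]\in H^1_f(K;T)$. Hence $[z_T]\in H^1_f(K;T)$. The change is $z\smile u$, with class $[z_T]\smile c_T$. This is zero by Lemma \ref{lem: local conditions}.
\end{proof}

\subsection{Proof of the main theorem}

Corollary \ref{cor: good} below shows that $\delta_v=0$ for almost all $v$. By Corollary \ref{cor: order}, it remains to compute $\langle c,c\rangle$.

Let $(\theta,u)$ be a splitting over $k$ with the chosen admissible half. In \eqref{eq: Flach} we take $a:=u_T$. Since $(d\theta)_T=-\frac12da$, it follows from \eqref{eq: factors} that
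\[
d(\theta\smile\lambda_0)\equiv d\theta\smile u\equiv\tfrac12da\smile\varphi\pmod2.
\]
The right side lies in the subcomplex $C^*(k;\mu_2)$ of $C^*(k;\sI/2)$, and the quotient complex is acyclic. So we can write
\[
\theta\smile\lambda_0\equiv\epsilon+d\eta\pmod 2,\qquad\epsilon\in C^2(k;\mu_2),\quad\eta\in C^1(k;\sI/2).
\]
Then $d\epsilon=\frac12da\smile\varphi$, so $\epsilon$ is a valid choice in \eqref{eq: Flach}.

For each place $v$, choose $z_v\in C^1(k_v;\sP)$ such that $(\theta+z_v,u-2z_v)$ is an $f$-splitting. Then $a_v:=a-2(z_v)_T$ is also a valid choice in \eqref{eq: Flach}, and
\[
\frac{a-a_v}{2}\smile\varphi-\epsilon\equiv z_v\smile\lambda_0+\theta\smile\lambda_0+d\eta\equiv(\theta+z_v)\smile\lambda_0+d\eta\pmod2.
\]
The invariant of this cocycle is $\delta_v/2$ by definition. Summing over $v$ proves Theorem \ref{thm: main}. \qed

\section{Calculation of the local invariant}\label{sec: local}

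In this section $K$ is a local field and $\ol\theta$ is an admissible half. We write $\int$ for the pushforward $H^{4d}(X;\Z_2(2d))\to H^2(K;\Z_2(1))$. The target is $\Z_2$ if $K$ is non-archimedean and $0$ otherwise. The product of two algebraic classes of codimension $d$ is zero, because $2d>\dim X$. In particular $\lambda^2=0$.

\subsection{A description by cohomology classes}

Let $F\subset H^{2d}(X;\Z_2(d))\otimes\Q_2$ be the space of geometrically trivial classes with Abel-Jacobi invariant in $H^1_f(K;V)$. By \eqref{eq: AJ product}, $F$ is isotropic for the pairing $\int yy'$.

\begin{prop}\label{prop: classes}
Suppose that $\theta\in H^{2d}(X;\Z_2(d))$ restricts to $\ol\theta$ and that $\lambda-2\theta$ maps into $F$. Then
\[
\delta(X)\equiv\int\theta\lambda=\int\theta^2\pmod2.
\]
Such a class $\theta$ exists if $K$ is non-archimedean and $H^{2d}(\ol X;\Z_2)$ is torsion-free.
\end{prop}

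\begin{proof}
The class $\lambda-2\theta$ is geometrically trivial, so it is represented by a cocycle $u$ of $\sP$. Together with a cocycle for $\theta$ this is an $f$-splitting, which gives the congruence. The equality follows from $\int(\lambda-2\theta)^2=0=\int\lambda^2$.

For the last claim, take an $f$-splitting and put $\sS:=\ker(\sP\to T)$. Then $d\theta$ is a $2$-cocycle of $\sS$. By Poincar\'e duality $H^n(\ol X;\Z_2)$ is torsion-free, so $\sS$ has cohomology only in negative degrees. As $K$ has cohomological dimension $2$, we get $H^2(K;\sS)=0$. A move of type (c) with $z\in C^1(K;\sS)$ now makes $\theta$ a cocycle without changing $u_T$.
\end{proof}

\begin{cor}\label{cor: real}
If $K=\R$ and $\ol\theta$ lifts to $H^{2d}(X;\Z_2(d))$, then $\delta(X)=0$.
\end{cor}

\begin{proof}
Here $H^1(K;V)=0$ and $H^2(K;\Z_2(1))=0$.
\end{proof}

\begin{cor}\label{cor: good}
Let $K$ be non-archimedean of odd residue characteristic. Suppose that $X$ has a proper flat model $\mathcal X$, with special fiber $X_0$, such that $\lambda$ extends to $\mathcal X$ and the specialization map $H^{2d}(\ol X_0;\Z_2)\to H^{2d}(\ol X;\Z_2)$ is bijective. Then $\delta(X)=0$. In particular this holds if $X$ has good reduction.
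\end{cor}

\begin{proof}
By proper base change, $\mathcal X$ has the same cohomology as $X_0$. The residue field is finite, so the invariant class $\ol\theta$ lifts to some $\theta\in H^{2d}(\mathcal X;\Z_2(d))$. The class $\lambda-2\theta$ vanishes on $\ol X_0$, hence over the maximal unramified extension of $K$. Its Abel-Jacobi invariant is therefore unramified, and Proposition \ref{prop: classes} applies. Finally, $\theta\lambda$ comes from $H^{4d}(X_0;\Z_2(2d))$, which is zero as $4d>2n+1$.
\end{proof}

\begin{cor}\label{cor: odd}
Let $K$ be non-archimedean and let $H^{2d}(\ol X;\Z_2)$ be torsion-free. Suppose that some $y\in H^{2d}(X;\Z_2(d))$ maps into $\Q_2\lambda+F$ and that $\int y\lambda$ is odd. Then $\delta(X)=1$.
\end{cor}

\begin{proof}
Take $\theta$ as in Proposition \ref{prop: classes}, so that $\theta\in\frac12\lambda+F$. Write $y\in r\lambda+F$ with $r\in\Q_2$. Since $\lambda$ and $F$ are each isotropic,
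\[
\int y^2=2r\int y\lambda,\qquad 2\int\theta y=\int y\lambda+2r\int\theta\lambda.
\]
All four integrals lie in $\Z_2$. The first equation shows that $2r\in\Z_2$, and the second then shows that $\int\theta\lambda$ is odd.
\end{proof}

\subsection{Curves}

\begin{prop}\label{prop: curves}
Let $X$ be a curve of genus $g$. Then $\delta(X)=0$ if and only if $X$ has a divisor of degree $g-1$ over $K$. If there is no such divisor and $K$ is non-archimedean, then there is a class $y$ as in Corollary \ref{cor: odd}.
\end{prop}

\begin{proof}
Here $\lambda$ is the anticanonical class. The Abel-Jacobi invariant of a divisor of degree zero is a Kummer class, and so lies in $H^1_f(K;T)$ \cite[Example 3.11]{BK90}. If $D$ has degree $g-1$, then Proposition \ref{prop: classes} applies to $\theta=-[D]$ and gives $\delta(X)=0$. Assume now that no such $D$ exists.

Let $K$ be non-archimedean, and let $I$ be the index of $X$. Then $(2g-2)/I$ is an odd integer. The kernel of $\Q/\Z=\Br(K)\to\Br(X)$ is $\frac1I\Z/\Z$ (see \cite{Li69}, and \cite[\S 9]{Sa86} in positive characteristic). Let $\beta\in H^2(X;\Z_2(1))$ be the pullback of $1\in H^2(K;\Z_2(1))$. Its image in the Tate module $T_2\Br(X)$ is then divisible by $I$. By the Kummer sequence
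\[
0\to\varprojlim_m\Pic(X)/2^m\to H^2(X;\Z_2(1))\to T_2\Br(X)\to0,
\]
we can write $\beta+D=Iy$ with $D$ in the group on the left. Both $\beta$ and $D$ map into $\Q_2\lambda+F$, since $\AJ(\beta)=0$ and $\deg\lambda\neq0$. Moreover $\int y\lambda=(2-2g)/I$ is odd. So $\delta(X)=1$ by Corollary \ref{cor: odd}.

The remaining case is $K=\R$, with $X(\R)$ empty and $g$ even. The constants give a quasi-isomorphism $\Z_2(1)[1]\to\sS$. Hence there is an $f$-splitting for which $d\theta$ is a cocycle $\gamma\in Z^3(\R;\Z_2(1))$. If $\gamma$ were a coboundary, then $X$ would carry a class in $H^2(X;\Z_2(1))$ of odd degree $1-g$. By the projection formula $H^*(\R;\Z/2\Z)$ would inject into $H^*(X;\Z/2\Z)$, which vanishes above degree $2$. So $[\gamma]\neq0$. By \eqref{eq: coboundary}, the Bockstein of $[\theta\smile\lambda_0\bmod2]$ is $[\gamma\smile\theta]=(1-g)[\gamma]\neq0$. Thus $\delta(X)=1$.
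\end{proof}

\section{Hypersurfaces}\label{sec: hypersurfaces}

The geometric cohomology of a smooth complete intersection is torsion-free, so in this section $M=T/2$ and the half is unique. We write $h$ for the hyperplane class.

\subsection{The Wu class of a complete intersection}

\begin{prop}\label{prop: ci}
Let $X$ be a smooth complete intersection of dimension $2d-1$, and suppose that exactly $s$ of its equations have even degree. Then $\lambda=mh^d$ for an integer $m\equiv\binom{d+s-1}{d}\pmod2$. If this binomial coefficient is even and the ground field is global, then the pairing on $\Sha(X)$ is alternating.
\end{prop}

\begin{proof}
Let the degrees be $e_1,\dots,e_r$. Then $m$ is the coefficient of $h^d$ in
\[
Q(h)^{n+r+1}\prod_jQ(e_jh)^{-1}\equiv Q(h)^{n+s+1}\pmod2.
\]
The right side is the Wu class of $\PP^{n+s}$ over a separably closed field. By \eqref{eq: Wu}, its coefficient of $h^d$ is $\int\Sq^{2d}h^{n+s-d}=\binom{d+s-1}{d}$. If $m$ is even, then $c_T=0$ by Theorem \ref{thm: theta}, and we conclude by Theorem \ref{thm: MS}.
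\end{proof}

The case $s=0$ gives Theorem \ref{thm: hypersurfaces}(1). From now on $X\subset\PP^{2d}$ is a smooth hypersurface of even degree $e\geq4$, with $d\geq2$. Then $s=1$, so $m$ is odd.

\subsection{Cones over plane curves}

\begin{prop}\label{prop: cone}
Let $Y$ be a smooth plane curve $G(x_0,x_1,x_2)=0$ of degree $e$ over a local field $K$ of characteristic zero, and let $X$ be the smooth hypersurface
\[
G(x_0,x_1,x_2)+\sum_{i=1}^{d-1}(y_i^e-z_i^e)=0.
\]
If $\delta(Y)=0$, then $\delta(X)=0$. If $\delta(Y)=1$ and $K$ is non-archimedean, then $\delta(X)=1$.
\end{prop}

\begin{proof}
The $d-1$ hyperplanes $y_i=z_i$ cut out on $X$ a cone over $Y$ with vertex $\PP^{d-2}$. Blowing up the vertex gives a $\PP^{d-1}$-bundle $\rho\colon Z\to Y$ and a map $j\colon Z\to X$ with $j_*1=h^{d-1}$. Consider the correspondence
\[
\Phi:=j_*\rho^*\colon H^2(Y;\Z_2(1))\to H^{2d}(X;\Z_2(d)).
\]
Let $h_Y$ be the hyperplane class of $Y$. The difference $j^*h-\rho^*h_Y$ is the class of the exceptional divisor $Y\times\PP^{d-2}$, which $j$ contracts. Hence $\Phi(h_Y)=h^d$. The hyperplanes $z_i=0$ cut out a section of $\rho$ on which $j^*h=h_Y$, so $\rho_*j^*h^d=h_Y$. By the projection formula,
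\[
\int_X\Phi(y)h^d=\int_Yyh_Y.
\]

Now $\lambda_Y=(3-e)h_Y$ and $\lambda_X=mh^d$, so $\lambda_X=\kappa\Phi(\lambda_Y)$ with $\kappa\in\Z_2^\times$, and $\int\Phi(y)\lambda_X$ has the same parity as $\int y\lambda_Y$. Abel-Jacobi invariants are compatible with correspondences and $H^1_f$ is functorial, so $\Phi$ sends the space $F$ for $Y$ into the space $F$ for $X$.

If $\delta(Y)=0$, let $D$ be a divisor of degree $g-1$ on $Y$, and apply Proposition \ref{prop: classes} to the algebraic class $-\kappa\Phi[D]$. If $\delta(Y)=1$, take $y$ as in Proposition \ref{prop: curves}, and apply Corollary \ref{cor: odd} to $\Phi(y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: hypersurfaces}(2)]
Let $Y$ be the genus $3$ curve $x_0^4+px_1^4+p^2x_2^4=0$, which is one of the examples of \cite{PS99}. By Proposition \ref{prop: cone} and Theorem \ref{thm: main}, it is enough to check that $p$ is its only deficient place. It has good reduction away from $2p$ and a divisor of degree $2$ over $\R$. It has a point over $\Q_2$, where $-p$ is a fourth power.

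Suppose that $Y$ has a point over an extension of $\Q_p$ with ramification index $r$ not divisible by $4$. Two of the three terms of the equation must attain the minimal valuation. These can only be the first and the third, and then $r$ is even and $-1$ is a square in the residue field. As $p\equiv3\pmod4$, the residue degree is even. So every closed point of $Y_{\Q_p}$ has degree divisible by $4$, and $p$ is deficient.
\end{proof}

\begin{lemma}\label{lem: deficient exists}
If $p\equiv1\pmod e$, there is a deficient hypersurface of degree $e$ in $\PP^{2d}_{\Q_p}$.
\end{lemma}

\begin{proof}
Let $a\in\Z$ be a primitive root mod $p$, and let $Y$ be the curve $x_0^e-ax_1^e+px_2^e=0$. Consider a point of $Y$ over a finite extension of $\Q_p$. If $a$ is an $e$th power in the residue field, then $e$ divides the residue degree, by Kummer theory. Otherwise $x_0^e-ax_1^e$ is non-zero with valuation divisible by $e$, so $e$ divides the ramification index. Thus $e$ divides the degree of every divisor on $Y$. It does not divide $g-1=e(e-3)/2$, so $Y$ is deficient, and Proposition \ref{prop: cone} applies.
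\end{proof}

\subsection{Variation in families}

Let $\A^r$ be the space of forms of degree $e$ in $2d+1$ variables. For a form $t$, we write $X_t$ for the hypersurface and $T_t$ for its lattice.

\begin{prop}\label{prop: constant}
Let $t_0\in\A^r(\Q_p)$ be a smooth form. If $p=2$, assume that $t_0$ is integral with smooth reduction. Then $\delta(X_t)=\delta(X_{t_0})$ for all $t$ close to $t_0$.
\end{prop}

\begin{proof}
Put $K=\Q_p$. We first describe $\delta(X)$ with finite coefficients. Let $[2]$ denote the map on cohomology induced by $\Z/2\Z\hookrightarrow\Z/4\Z(d)$. Suppose that $\eta\in H^{2d}(X;\Z/2\Z)$ satisfies
\begin{equation}\label{eq: mod 4}
\lambda-[2]\eta\text{ is geometrically trivial mod $4$, and }\AJ(\lambda-[2]\eta)\in W_2.
\end{equation}
The reduction of the class $\theta$ of Proposition \ref{prop: classes} is one such class. We claim that $\delta(X)=\int\eta\lambda$ for all of them. The map $[2]$ is injective on the cohomology of $\ol X$, so $\eta-\theta$ is geometrically trivial. We have $[2]\AJ(\eta-\theta)\in W_2$, and so $\AJ(\eta-\theta)\in W_1$ by Lemma \ref{lem: local conditions}. By \eqref{eq: AJ product} and Theorem \ref{thm: theta},
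\[
\int(\eta-\theta)\lambda=\AJ(\eta-\theta)\smile c_T=0,
\]
which proves the claim.

Over the henselization of $\A^r_K$ at $t_0$, every finite locally constant sheaf is pulled back from $K$. Its cohomology, and that of the universal hypersurface with finite coefficients, is computed on the closed fiber. The henselization is a limit of \'etale neighborhoods with residue field $K$, and each of these has a unique germ of a $p$-adic analytic section through its base point. We conclude the following.
\begin{itemize}
\item For each $i$ and all $t$ close enough to $t_0$, there is a Galois isomorphism $T_t/2^i\cong T_{t_0}/2^i$. These isomorphisms are compatible as $i$ varies.
\item Fix $\eta_{t_0}$ satisfying \eqref{eq: mod 4}. For $t$ close to $t_0$ it extends to a class $\eta_t$ with $\int\eta_t\lambda=\int\eta_{t_0}\lambda$, such that $\lambda-[2]\eta_t$ is geometrically trivial and has the same Abel-Jacobi invariant in $H^1(K;T_{t_0}/4)$ as at $t_0$.
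\end{itemize}
It remains to show that $W_2(t)=W_2(t_0)$ inside $H^1(K;T_{t_0}/4)$ for $t$ close to $t_0$. By Lemma \ref{lem: local conditions} the two groups have the same order, so one inclusion suffices.

Suppose that $t_i\to t_0$, and that $a_i\in H^1_f(K;T_{t_i})$ has reduction mod $4$ outside $W_2(t_0)$. The groups $H^1(K;T_{t_0}/2^j)$ are finite. After passing to a subsequence, there is therefore a class $a\in H^1(K;T_{t_0})$ such that, for each $j$, we have $a_i\equiv a\pmod{2^j}$ for large $i$. We obtain a contradiction by showing that $a\in H^1_f(K;T_{t_0})$.

If $p$ is odd, the weight-monodromy conjecture holds for $X_{t_0}$ \cite[Theorem 9.6]{Sch12}. So the inertia invariants of $V=T_{t_0}\otimes\Q_2$ have weights at most $-1$, and $H^0(K;V)=0$. Duality and the Euler characteristic formula give $H^1(K;V)=0$, so every class lies in $H^1_f(K;T_{t_0})$.

If $p=2$, then $X_{t_0}$ and almost all $X_{t_i}$ have good reduction. Their cohomology is crystalline \cite{Fa89}, and $H^1_f$ classifies crystalline extensions. The extension of $\Z_2$ by $T_{t_0}$ defined by $a$ is thus congruent, modulo each power of $2$, to a lattice in a crystalline representation with Hodge-Tate weights in a fixed interval. By Liu's theorem \cite{Liu07}, any lattice with this property is crystalline. Hence $a\in H^1_f(K;T_{t_0})$.
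\end{proof}

Let $f$ be the universal hypersurface over the scheme of non-zero forms in $\A^r_{\Z[1/2]}$. Let $S$ be the largest open subscheme on which $R^{2d}f_*(\Z/2\Z)$ is locally constant. It contains the smooth forms, so the sheaf has rank one on $S$.

\begin{lemma}\label{lem: nodal}
The complement of $S_\Q$ in $\A^r_\Q$ has codimension at least $2$. If $p$ is odd and $t\in S(\Z_p)$ is smooth over $\Q_p$, then $X_t$ is not deficient over $\Q_p$.
\end{lemma}

\begin{proof}
A constructible sheaf which is locally constant on an open subset of $\A^r_\Q$ remains so on an open neighborhood of it in $\A^r_{\Z[1/2]}$. So the first claim can be checked over $\CC$. The discriminant is irreducible, and its general member $X_0$ has exactly one singular point, an ordinary double point. For a nearby smooth fiber $X$ there is an exact sequence
\[
H^n(X;\Z/2\Z)\to\Z/2\Z\to H^{2d}(X_0;\Z/2\Z)\to H^{2d}(X;\Z/2\Z)\to0,
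\]
in which the first map is evaluation on the vanishing cycle. The vanishing cycles are conjugate up to sign and generate the non-zero lattice $H_n(X;\Z)$ \cite{La81}. They are therefore non-zero mod $2$, and the specialization map is bijective. So $S_\Q$ contains the general point of the discriminant.

For the second claim, let $X_0$ be the special fiber. The group $H^{2d}(\ol X_0;\Z/2\Z)$ has order $2$, so $H^{2d}(\ol X_0;\Z_2)$ is cyclic. It contains the non-torsion class $h^d$, so it is free of rank one and surjects onto $H^{2d}(\ol X_0;\Z/2\Z)$. The specialization map is bijective mod $2$, hence bijective. Now apply Corollary \ref{cor: good}.
\end{proof}

\subsection{Densities}

We use the following form of Ekedahl's sieve \cite{Ek91}, \cite[\S 9]{PS99}. Let $U_\infty\subset\R^r$ be an open cone with boundary of measure zero, and let $U_p\subset\Z_p^r$ be open and closed for each prime $p$. Suppose that for almost all $p$, the complement of $U_p$ reduces into a fixed closed subscheme of $\A^r_\Z$ whose generic fiber has codimension at least $2$. Then the integer vectors lying in every $U_v$ have a density, equal to the product of the local densities. The factor at $p$ is $1-O(p^{-2})$, so the product is positive if every $U_v$ is non-empty.

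\begin{proof}[Proof of Theorem \ref{thm: hypersurfaces}(3)]
There is a smooth form of degree $e$ over every $\F_p$: take the Fermat form if $p\nmid e$, and $x_0^e+\sum_{i=0}^{2d-1}x_ix_{i+1}^{e-1}$ if $p\mid e$. Fix a prime $p_0\equiv1\pmod e$. We impose the following local conditions.
\begin{itemize}
\item Let $U_\infty$ be the cone over a small ball around $x_0^e+x_1^e-x_2^e+\sum(y_i^e-z_i^e)$. This hypersurface contains a real linear space of dimension $d-1$, so $H^{2d}(X_\R;\Z_2(d))\to H^{2d}(\ol X;\Z_2(d))$ is surjective. The source is the equivariant cohomology of $X(\CC)$, so surjectivity persists on $U_\infty$ by the equivariant Ehresmann theorem. Thus $\delta_\infty=0$ on $U_\infty$, by Corollary \ref{cor: real}.
\item Let $U_2$ be a small ball around a form with smooth reduction. Then $\delta_2$ is constant on $U_2$, by Proposition \ref{prop: constant}.
\item For $p\neq2,p_0$, let $U_p:=S(\Z_p)$. Then $\delta_p=0$ for smooth forms in $U_p$, by Lemma \ref{lem: nodal}.
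\end{itemize}
At $p_0$ we make two choices. The first is $U_{p_0}:=S(\Z_{p_0})$, which gives $\delta_{p_0}=0$. The second is a small ball around the form of Lemma \ref{lem: deficient exists}, which gives $\delta_{p_0}=1$ by Proposition \ref{prop: constant}.

Each choice defines a set of smooth integral forms of positive density. The number of deficient places is constant on each set, and the two values differ by one. By Theorem \ref{thm: main}, $\#\Sha(X)$ is a square on one set and twice a square on the other.
\end{proof}

\end{document}
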